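# Rigid Kähler–Einstein surfaces and minimal Lagrangian spheres that are not vanishing cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donaldson asked whether every Lagrangian sphere in a complex projective manifold is the vanishing cycle of a nodal degeneration. We show that the answer is no, even for minimal Lagrangian spheres in Kähler–Einstein surfaces. The examples are simply connected surfaces with ample canonical class and no infinitesimal deformation, containing totally geodesic Lagrangian spheres of arbitrarily small area.

We also embed the Milnor fibre of any isolated hypersurface singularity of dimension $n\ge2$, or of any singularity of class $T$, in a Kähler–Einstein manifold such that every projective manifold symplectomorphic to it is rigid.

## 1. Introduction

Let $X$ be a complex projective manifold with ample canonical class, and let $\omega_X$ be its Kähler–Einstein form, with $\mathrm{Ric}(\omega_X)=-\omega_X$. When $X$ is deformed until it acquires a node, a Lagrangian sphere, the vanishing cycle, is contracted to a point.

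Biquard and Rollin [BR] showed that the metric detects this sphere. Near a surface with singularities of class $T$, and under a non degeneracy hypothesis, they represent the Lagrangian vanishing cycles by small Hamiltonian stationary spheres, which are minimal in the Einstein case. The passage from a degeneration to its metric geometry has since been developed in several directions, see for instance [HS, PTT, dBS, Ta].

This paper is about the converse. Donaldson [Do] asked whether every Lagrangian sphere in a projective manifold comes from an algebraic degeneration. The classification results for rational surfaces [Hi, Ev, BLW] support a positive answer, and Auroux [Au] discusses the question for Horikawa surfaces. After [BR], one may at least expect a *minimal* Lagrangian sphere of *small area* to signal a nearby nodal surface, as a short geodesic does on a Riemann surface. We show that both statements are false.

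### 1.1. Rigid surfaces with minimal Lagrangian spheres

Two manifolds are called deformation equivalent if they are joined by a chain of smooth projective families over a disc $\Delta$.

**Definition 1.** A projective manifold $X$ is *rigid* if it is isomorphic to every manifold deformation equivalent to it. A *degeneration* of $X$ is a flat projective morphism $\mathcal M\to\Delta$, with $K_{\mathcal M}$ $\mathbb Q$-Cartier, such that the fibres $\mathcal M_t$, $t\neq0$, are smooth and deformation equivalent to $X$, while $\mathcal M_0$ is singular, normal and log terminal.

Nodes in dimension $n\ge2$ and singularities of class $T$ are log terminal.

**Theorem A.** *For every $\varepsilon>0$ there is a smooth projective surface $X$ with the following properties.*

1. *$X$ is simply connected, $K_X$ is ample and $H^1(X,T_X)=0$.*
2. *$(X,\omega_X)$ contains an embedded totally geodesic Lagrangian sphere $S$ of area less than $\varepsilon$, and an embedded totally geodesic Lagrangian $\mathbb{RP}^2$.*
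3. *$X$ is rigid and has no degeneration. Moreover, the homology class of $S$ is not the vanishing class of a node in any flat projective family, whatever the other singularities of the central fibre.*

The surfaces are explicit. They are $(\mathbb Z/2)^3$-covers of a rational surface, branched along curves of three pencils indexed by roots of unity. The sphere lies over a small real triangle bounded by three of these curves. To contract it one would have to make the three curves concurrent, and incidences elsewhere in the configuration prevent them from moving.

The construction is modelled on Burniat surfaces. We borrow from [In, BC1] the idea of relating such covers to hypersurfaces in a product of three curves, and the computation of their deformations by logarithmic forms. Covers branched over special configurations have been used to control deformations in many works, including [Hir, KK, Va, BBP].

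Statement 1 seems to be of independent interest. Bauer and Catanese [BC2] observed that the known rigid surfaces of general type were aspherical, and asked whether this is necessary. We know of no earlier simply connected example.

**Corollary B.** *The surface $X$ can be chosen so that the symplectomorphisms of $(X,\omega_X)$ act on $H_2(X,\mathbb Z)$ through a group containing a non abelian free group, and infinitely many classes are represented by Lagrangian spheres. On the other hand, the monodromy of all smooth projective families containing $X$ lies in one finite group.*

### 1.2. Milnor fibres

Theorem A leaves open a weaker form of the question: the sphere might vanish in a degeneration of another projective manifold, symplectomorphic to $X$ but not deformation equivalent to it. The next result excludes this too, in all dimensions. Let $\omega_0$ be the standard symplectic form of $\mathbb C^{n+1}$.

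**Theorem C.** *Let $n\ge2$, and consider*

- *a finite group $\Lambda$ of diagonal matrices, possibly trivial, acting freely on $\mathbb C^{n+1}\setminus\{0\}$;*
- *a $\Lambda$-invariant polynomial $f$, and a compact $\Lambda$-invariant domain $W$ in the manifold $\{f=0,\ df\neq0\}\setminus\{0\}$.*

*Then there is a projective manifold $X$ of dimension $n$, with $K_X$ ample, such that:*

1. *$(W/\Lambda,c\,\omega_0)$ embeds symplectically in $(X,\omega_X)$ for all small $c>0$;*
2. *up to isomorphism, only finitely many projective manifolds carry a Kähler form symplectomorphic to $\omega_X$. All of them are rigid, and none has a degeneration.*

*In each dimension $n\geq 2$ there is also an $X$ with property 2 which contains a totally geodesic Lagrangian $n$-sphere.*

With $\Lambda$ trivial, this covers the Milnor fibres of all isolated hypersurface singularities. With $f=z_0z_1-z_2^{dr}-1$ and $\Lambda$ of type $\frac1r(1,-1,a)$, it covers the remaining singularities of class $T$. The manifolds are branched covers of ball quotients, and their existence relies on a theorem of Stover and Toledo [StT].

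We also note in §6.2 that a known rigid Calabi–Yau threefold contains a Lagrangian sphere. Our methods say nothing about K3 surfaces or Fano manifolds, and we do not know whether the surfaces of Theorem A have property 2 of Theorem C.

### 1.3. Organization of the paper

Section 2 shows that rigidity excludes vanishing cycles. The surfaces of Theorem A are constructed in section 3, and their Lagrangian spheres in section 4. Theorem C is proved in section 5, which is independent of sections 3 and 4. Section 6 contains the proof of Corollary B and the Calabi–Yau example.

## 2. Degenerations and rigidity

### 2.1. Isotrivial families

The following lemma is a variant of the theorem of Matsusaka and Mumford [MM]. The argument is standard.

**Lemma 2.** *Let $\mathcal M\to\Delta$ be flat and projective, smooth over $\Delta\setminus\{0\}$, with $K_{\mathcal M}$ $\mathbb Q$-Cartier and $\mathcal M_0$ normal and log terminal (possibly smooth). Suppose that uncountably many fibres are isomorphic to a manifold $X$ of Kodaira dimension $\kappa(X)\ge0$. Then $\mathcal M_0\simeq X$.*

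*Proof.* Shrink $\Delta$ slightly, keeping uncountably many of these fibres. The graphs of isomorphisms $X\to\mathcal M_t$ form a Zariski open subset $I$ of the relative Hilbert scheme of $X\times\mathcal M\to\Delta$. This scheme has countably many irreducible components, each proper over $\Delta$. So some component meets $I$ and maps onto $\Delta$.

In this component, choose a holomorphic arc starting above $0$, whose other points lie in $I$ and above $\Delta\setminus\{0\}$. After base change to the arc, we have a bimeromorphic map $X\times\Delta\dashrightarrow\mathcal M$ which is an isomorphism over $\Delta\setminus\{0\}$.

Choose $0\neq s\in H^0(X,kK_X)$ and put $\eta=s\otimes(dt/t)^k$. For a prime divisor $E$ above $t=0$ on a common resolution of the two families, set
$$w(E)=\frac{1+k^{-1}\operatorname{ord}_E\eta}{\operatorname{ord}_Et}.$$
As a meromorphic section of $k(K_{\mathcal M}+\mathcal M_0)$, the form $\eta$ has divisor $kc\,\mathcal M_0+H$, where $H$ is effective and does not contain $\mathcal M_0$. If $A$ denotes the log discrepancy of the pair $(\mathcal M,\mathcal M_0)$, then
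$$w(E)=c+\frac{A(E)+k^{-1}\operatorname{ord}_EH}{\operatorname{ord}_Et}.$$
By inversion of adjunction [KM, Theorem 5.50], $A(E)>0$ unless $E$ is the strict transform of $\mathcal M_0$. Thus this strict transform is the unique minimizer of $w$. The same holds for $X\times\{0\}$, so the bimeromorphic map is an isomorphism in codimension one.

A relatively ample line bundle on $\mathcal M$ therefore defines a line bundle on $X\times\Delta$. It is ample on the general fibre, hence on all fibres, since its numerical class on $X$ is constant. The two families are then the Proj of the same algebra. ∎

**Corollary 3.** *Suppose $\kappa(X)\ge0$. If $H^1(X,T_X)=0$, then $X$ is rigid. If $X$ is rigid, it has no degeneration.*

*Proof.* If $H^1(X,T_X)=0$, the fibres near $X$ in a smooth family are isomorphic to $X$. Now apply Lemma 2 at each point of the disc. The second assertion is immediate from the lemma. ∎

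By the Fischer–Grauert theorem, a smooth proper family whose fibres are all isomorphic is locally trivial. So for rigid $X$, parallel transport of homology classes along deformations is induced by isomorphisms.

### 2.2. Areas and periods near a node

For $0<\tau\le\frac18$ put
$$Q_\tau=\{z\in\mathbb C^3:\ z_1^2+z_2^2+z_3^2=\tau,\ |z|<1\},\qquad \Omega=\frac{dz_1\wedge dz_2}{z_3},$$
and let $S_\tau=Q_\tau\cap\mathbb R^3$. The form $\Omega$ is holomorphic and nowhere zero on $Q_\tau$, and $\int_{S_\tau}|\Omega|=4\pi\sqrt\tau$.

**Lemma 4.** *There is a constant $C$, independent of $\tau$, such that:*

1. *if $\omega$ is a Kähler form on $Q_\tau$ with $\mathrm{Ric}(\omega)=-\omega$, and $S_\tau$ is Lagrangian, then $\mathrm{Area}_\omega(S_\tau)\le C\sqrt\tau$;*
2. *if $\alpha$ is a holomorphic $2$-form on $Q_\tau$, then $|\int_{S_\tau}\alpha|^2\le C\tau\int_{Q_\tau}\alpha\wedge\bar\alpha$.*

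*Proof.* Write $\omega^2=e^\varphi\,\Omega\wedge\bar\Omega$ and $\alpha=h\Omega$. The points of $Q_\tau\cap\{|z|=\frac12\}$ are centres of coordinate balls of uniform size, on which $\Omega$ is uniformly comparable to the standard form. At these points, the Ahlfors–Schwarz lemma for volume forms gives $\varphi\le C$, and the mean value inequality gives $|h|^2\le C\int\alpha\wedge\bar\alpha$.

Both $\varphi$ and $|h|^2$ are plurisubharmonic, the first because $i\partial\bar\partial\varphi=\omega$. So the bounds hold on $S_\tau$, by the maximum principle. Finally, the area element of a Lagrangian surface is a universal multiple of $e^{\varphi/2}|\Omega|$. ∎

**Corollary 5.** *Let $\mathcal M\to\Delta$ be a flat projective family whose fibres for $t\neq0$ are isomorphic to a smooth surface $X$. Suppose that $\mathcal M_0$, otherwise arbitrary, has a node. Then every holomorphic $2$-form on $X$ has zero period on the vanishing class of this node.*

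*Proof.* Trivialize the family along a ray, so that the vanishing class is a fixed class in $H_2(X,\mathbb Z)$. It is represented, for arbitrarily small $\tau$, by the sphere $S_\tau$ of an open subset $Q_\tau\subset X$. Apply the second part of Lemma 4. ∎

## 3. Simply connected rigid surfaces

### 3.1. The configuration

Let $Z\subset(\mathbb P^1)^3$ be the closure of the torus $\{x_1x_2x_3=1\}$. It is the toric del Pezzo surface of degree $6$, and $H^1(Z,T_Z)=0$. Each $x_\nu:Z\to\mathbb P^1$ is a conic bundle, singular only above $0$ and $\infty$. The classes $F_\nu$ of the fibres satisfy
$$F_\nu^2=0,\qquad F_\mu\cdot F_\nu=1\ \ (\mu\ne\nu),\qquad -K_Z=F_1+F_2+F_3 .$$

**Definition 6.** An integer $N$ and subsets $B_1,B_2,B_3\subset\mathbb Z/N$ are *admissible* if

- $N$ is divisible by $8$, and $N>4|B_\nu|$ for each $\nu$;
- $B_\nu$ consists of $b_\nu$ even and $b_\nu$ odd residues, where $b_1,b_2,b_3$ are pairwise distinct multiples of $4$.

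Fix admissible data. Put $A_\nu=(\mathbb Z/N)\setminus B_\nu$ and $\zeta=e^{2\pi i/N}$. Then $|A_\nu|>48$, and $A_\nu$ has $|A_\nu|/2$ elements of each parity, a multiple of $4$. We call *lines* the smooth rational curves
$$\ell_{\nu,a}=\{x_\nu=\zeta^a\},\qquad a\in A_\nu ,$$
and we denote their sum by $D$.

Two lines of the same pencil are disjoint. Two lines of different pencils meet transversally at one point of the torus. So $D$ has only ordinary double and triple points. The set $P$ of triple points corresponds to the solutions of
$$a_1+a_2+a_3=0,\qquad a_\nu\in A_\nu. \tag{3.1}$$
Every line contains a triple point, since $N>|B_\mu|+|B_\nu|$.

The next lemma, a familiar argument in additive combinatorics, will control both the fundamental group and the deformations.

**Lemma 7.** *Let $H$ be an abelian group, and let $\phi_\nu:A_\nu\to H$ satisfy $\sum_\nu\phi_\nu(a_\nu)=0$ for all solutions of (3.1). Then $\phi_\nu(a)=h_\nu+\lambda(a)$, where $\lambda:\mathbb Z/N\to H$ is a homomorphism and $h_1+h_2+h_3=0$.*

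*Proof.* Fix $d\in\mathbb Z/N$. Suppose that $a,a+d\in A_1$, that $b,b+d\in A_2$, and that $c=-a-b-d\in A_3$. Comparing the solutions $(a+d,b,c)$ and $(a,b+d,c)$ gives
$$\phi_1(a+d)-\phi_1(a)=\phi_2(b+d)-\phi_2(b).$$
For two given values of $a$, at most $2|B_2|+2|B_3|<N$ values of $b$ are excluded, so one $b$ serves for both. Hence the left side depends only on $d$. Call it $\lambda(d)$. By symmetry, $\phi_\nu(a+d)-\phi_\nu(a)=\lambda(d)$ for each $\nu$, whenever both terms are defined.

Given $d$ and $d'$, there is an $a$ with $a,\ a+d,\ a+d+d'\in A_1$. So $\lambda$ is additive, and each $\phi_\nu-\lambda$ is a constant $h_\nu$. Any solution of (3.1) gives $\sum h_\nu=0$. ∎

### 3.2. The covering

Let $\pi:Y\to Z$ be the blowup of $P$, with exceptional divisor $E=\sum_pE_p$. Strict transforms are denoted by a tilde. Put
$$u_\nu=\prod_{a\in A_\nu}(x_\nu-\zeta^a),\qquad v=\prod_{\nu=1}^3\ \prod_{a\in A_\nu,\ a\text{ odd}}(x_\nu-\zeta^a).$$
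We define $q:X\to Y$ to be the normalization of $Y$ in the field
$$\mathbb C(Z)\big(\sqrt{u_1u_3},\ \sqrt{u_2u_3},\ \sqrt v\,\big).$$
Its Galois group is $G=(\mathbb Z/2)^3$. With $e_1=(1,0,0)$, $e_2=(0,1,0)$, $e_3=(1,1,0)$ and $e=(0,0,1)$, the inertia group of $\tilde\ell_{\nu,a}$ is generated by
$$g_{\nu,a}=e_\nu+a\,e .$$

There is no other ramification. Indeed, the three functions have even degree in each variable, so they have even order along the toric boundary. Along $E_p$, the local monodromy is $\sum_\nu g_{\nu,a_\nu}$, which vanishes by (3.1).

The divisor $\tilde D$ has simple normal crossings, and the two inertia groups at each crossing are distinct. Hence $X$ is smooth. Above each $E_p$ lie two rational $(-4)$-curves, so $X$ is the minimal resolution of a surface with singularities $\frac14(1,1)$, of class $T$.

**Lemma 8.** *$K_X$ is ample.*

*Proof.* We have $2K_X=q^*(2K_Y+\tilde D)$. Since $\tilde D=\pi^*D-3E$,
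$$2K_Y+\tilde D\ \equiv\ \pi^*\sum_\nu(|A_\nu|-2)F_\nu-E\ \equiv\ \tfrac13\tilde D+\pi^*\sum_\nu\big(\tfrac23|A_\nu|-2\big)F_\nu .$$
By the last expression, this class is $\mathbb Q$-effective and is positive on every curve not contained in $\tilde D$. The line $\ell_{1,a}$ has at most $|A_2|$ triple points. So by the middle expression, the degree on $\tilde\ell_{1,a}$ is at least $|A_3|-4>0$. The other pencils are similar, and the Nakai criterion applies. ∎

### 3.3. The fundamental group

**Proposition 9.** *$X$ is simply connected.*

*Proof.* Let $\Pi$ be the quotient of $\pi_1(Y\setminus\tilde D)$ by the squares of all meridians of $\tilde D$. Since $X$ is smooth and $q$ has ramification index $2$ along $\tilde D$, the group $\pi_1(X)$ is the kernel of the surjection $\Pi\to G$. We show that $|\Pi|\le8$.

Let $\widehat\Pi$ be the quotient of $\pi_1(Y\setminus(\tilde D\cup E))$ by the squares of all meridians of $\tilde D\cup E$. Let $\Gamma_\nu$ be the quotient of $\pi_1(\mathbb P^1\setminus\{u_\nu=0\})$ by the squares of all meridians. The maps $x_\nu$ induce a homomorphism
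$$\widehat\Pi\longrightarrow\Gamma_1\times\Gamma_2\times\Gamma_3. \tag{3.2}$$

We claim that (3.2) is an isomorphism. Let $C_\nu\to\mathbb P^1$ be the double cover defined by $\sqrt{u_\nu}$, and let $\widehat Z\subset C_1\times C_2\times C_3$ be the preimage of $Z$. It is an ample divisor, so by the Lefschetz theorem
$$\pi_1(\widehat Z)\simeq\pi_1(C_1)\times\pi_1(C_2)\times\pi_1(C_3).$$
The only singularities of $\widehat Z$ are nodes $w_1^2+w_2^2+w_3^2=0$ above the points of $P$. Their blowup $\widehat Y$ has the same fundamental group as $\widehat Z$. It is a smooth $(\mathbb Z/2)^3$-cover of $Y$, with ramification index $2$ along $\tilde D\cup E$. Thus the two sides of (3.2) are extensions of $(\mathbb Z/2)^3$ by $\pi_1(\widehat Y)$ and by $\prod\pi_1(C_\nu)$ respectively. The claim follows from the five lemma.

Now $\Pi$ is the quotient of $\widehat\Pi$ by the meridians of the $E_p$. If $p$ corresponds to $(a_1,a_2,a_3)$, such a meridian is a product $\gamma_1\gamma_2\gamma_3$, where $\gamma_\nu\in\Gamma_\nu$ is a meridian of $\zeta^{a_\nu}$. The element $\gamma_1$ commutes with $\Gamma_2$ and $\Gamma_3$. In $\Pi$ it equals $(\gamma_2\gamma_3)^{-1}$, so it also commutes with the image of $\Gamma_1$. Hence it is central in $\Pi$, and so are $\gamma_2$ and $\gamma_3$.

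Every line contains a triple point. Therefore all the meridians are central, and $\Pi$ is an abelian group of exponent $2$. The classes $\phi_\nu(a)\in\Pi$ of the meridians of the $\ell_{\nu,a}$ satisfy the hypothesis of Lemma 7. So $\Pi$ is generated by the three elements $h_1,h_2,\lambda(1)$. ∎

### 3.4. Deformation theory

**Proposition 10.** *$H^1(X,T_X)=0$.*

For a character $\chi:G\to\mathbb Z/2$, write $D=D^0+D^1$, where $D^j$ is the sum of the lines $\ell_{\nu,a}$ with $\chi(g_{\nu,a})=j$. Let $L_\chi$ be the line bundle on $Y$ with $2L_\chi\sim\tilde D^1$. By [Pa, Proposition 4.1], the $\chi$-eigensheaf of $q_*T_X$ is
$$T_Y(-\log\tilde D^0)\otimes L_\chi^{-1}. \tag{3.3}$$
We show that each of these sheaves has vanishing $H^1$.

*Proof for $\chi=0$.* Write $\mathcal N$ for normal bundles, and consider
$$0\to T_Y(-\log\tilde D)\to T_Y\to\bigoplus_\ell\mathcal N_{\tilde\ell}\to0 .$$
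Each $\tilde\ell$ has negative self-intersection. So the group to be computed is the kernel of $H^1(T_Y)\to\bigoplus_\ell H^1(\mathcal N_{\tilde\ell})$.

We have $\pi_*T_Y=\mathcal I_P\otimes T_Z$, $R^1\pi_*T_Y=0$ and $\mathcal N_{\tilde\ell}=\mathcal N_\ell(-P\cap\ell)$. The bundle $\mathcal N_{\ell_{\nu,a}}$ is trivialized by $d\log x_\nu$. Therefore the map in question is the natural projection
$$\Big(\bigoplus_{p\in P}T_pZ\Big)\Big/H^0(T_Z)\longrightarrow\bigoplus_\ell\Big(\bigoplus_{p\in P\cap\ell}\mathcal N_{\ell,p}\Big)\Big/H^0(\mathcal N_\ell).$$
A family $(\xi_p)$ is in the kernel when, for $p\in\ell_{\nu,a}$, the number $d\log x_\nu(\xi_p)$ depends only on $\nu$ and $a$. Call it $\phi_\nu(a)$.

Since $\sum d\log x_\nu=0$, Lemma 7 applies with $H=\mathbb C$. There is no nonzero homomorphism $\mathbb Z/N\to\mathbb C$, so the $\phi_\nu$ are constant. Thus $(\xi_p)$ is the restriction of a vector field of the torus action, and the kernel is zero.

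*Proof for $\chi\ne0$.* By Serre duality, we must show that $H^1(Y,\mathcal F)=0$, where
$$\mathcal F=\Omega^1_Y(\log\tilde D^0)\otimes K_Y\otimes L_\chi .$$

*Step 1: counting double points.* For a line $\ell\subset D^0$, let $\delta_\ell$ be the number of double points of $D$ on $\ell\cap D^1$. We claim that
$$\delta_\ell\ge4,\qquad\text{and}\qquad\delta_\ell\ge8\ \text{ if }\chi(e)=0. \tag{3.4}$$
Say $\ell=\ell_{1,a}$. For $b\in\mathbb Z/N$ put $c=-a-b$. As $\chi(g_{1,a})=0$, we have $\chi(g_{2,b})=\chi(g_{3,c})$. The elements $g_{1,a},g_{2,0},g_{2,1}$ generate $G$. So this common value is $1$ for all $b$ of at least one parity, and for all $b$ if $\chi(e)=0$.

In a given parity class, $b_2$ values of $b$ satisfy $b\in B_2$, and $b_3$ values satisfy $c\in B_3$. Hence at least $|b_2-b_3|\ge4$ values satisfy exactly one of these conditions. Each of them gives a double point on $\ell$, and (3.4) follows.

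*Step 2: a contraction.* We choose a map $\rho:Y\to Z'$ as follows.

- If $\chi(e)=1$, then $D^1$ contains half of the lines of each pencil. Take $Z'=Z$.
- If $\chi(e)=0$, then $D^1$ consists of all the lines of two pencils, say the first two. Take $Z'=\mathbb P^1\times\mathbb P^1$, using $(x_1,x_2)$. The map $Z\to Z'$ is the blowup of $(0,\infty)$ and $(\infty,0)$. These points are not on $D^1$. The lines of $D^0$ become smooth curves of bidegree $(1,1)$, passing through both points with distinct tangents.

We keep the same notation for the images of curves in $Z'$. In both cases $Z'$ is toric, and the line bundle $\mathcal L=K_{Z'}+\frac12D^1$ is ample. For $\ell\subset D^0$, the degree $K_{Z'}\cdot\ell$ is $-2$ in the first case and $-4$ in the second.

The map $\rho$ is the blowup of a finite set $P'\sqcup P''$. Through a point of $P'$ pass two components of $D^1$ and $s=1$ component of $D^0$. Through a point of $P''$ pass no component of $D^1$ and $s\ge3$ components of $D^0$. Consequently
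$$K_Y\otimes L_\chi=\rho^*\mathcal L\otimes\mathcal O\Big(\sum_{p\in P''}E_p\Big).$$

*Step 3: $R^1\rho_*\mathcal F=0$.* On an exceptional curve we have
$$0\to\mathcal O(1)\to\Omega^1_Y(\log\tilde D^0)|_{E_p}\to\mathcal O(s-2)\to0 .$$
So $\mathcal F|_{E_p}$ is an extension of line bundles of degrees $1$ and $-1$ if $p\in P'$, and of degrees $0$ and $s-3$ if $p\in P''$. Hence $H^1(\mathcal F|_{E_p}\otimes\mathcal O(j))=0$ for all $j\ge0$. The theorem on formal functions gives $R^1\rho_*\mathcal F=0$.

*Step 4: $H^1(\rho_*\mathcal F)=0$.* Let $\mathcal G$ be the sheaf of meromorphic $1$-forms on $Z'$ generated by $\Omega^1_{Z'}$ and by the forms $h\,dy/y$, where $y$ is a local equation of a component of $D^0$ and $h$ vanishes on $P'$.

These forms pull back to sections of $\Omega^1_Y(\log\tilde D^0)(\sum_{P''}E_p)$. Indeed, $dy/y$ acquires a simple pole along $E_p$, which is allowed for $p\in P''$ and is cancelled by $h$ for $p\in P'$. Thus $\mathcal G\otimes\mathcal L\subset\rho_*\mathcal F$, and the quotient has finite support. It is enough to show that $H^1(\mathcal G\otimes\mathcal L)=0$.

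Taking residues gives
$$0\to\Omega^1_{Z'}\otimes\mathcal L\to\mathcal G\otimes\mathcal L\to\bigoplus_{\ell\subset D^0}\mathcal L|_\ell(-P'\cap\ell)\to0 .$$
The first term has no $H^1$, by the Bott vanishing theorem for toric varieties [CLS, Theorem 9.3.1]. Since $D^1\cdot\ell=2|P'\cap\ell|+\delta_\ell$, the summand indexed by the rational curve $\ell$ has degree
$$K_{Z'}\cdot\ell+\tfrac12\delta_\ell .$$
This is nonnegative by (3.4). So the last term has no $H^1$ either. ∎

## 4. Minimal Lagrangian spheres

### 4.1. Real triangles

The antiholomorphic involution $\sigma:(x_\nu)\mapsto(1/\bar x_\nu)$ of $Z$ preserves every line, and lifts to $Y$. By Proposition 9, the covering $q$ corresponds to the subgroup normally generated by the squares of meridians. This subgroup is $\sigma$-invariant, so $\sigma$ lifts to $X$.

By uniqueness of the Kähler–Einstein metric, each lift is an isometry and sends $\omega_X$ to $-\omega_X$. A two-dimensional component of its fixed locus is therefore totally geodesic and Lagrangian. We now locate such components.

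**Definition 11.** A *cell* is a triple of integers $a=(a_1,a_2,a_3)$, with sum $d\neq0$, such that for each $\nu$ we have $a_\nu\in A_\nu$, while all the other integers of the closed interval with endpoints $a_\nu$ and $a_\nu-d$ belong to $B_\nu$.

Write $x_\nu=\exp(2\pi i\theta_\nu/N)$ with $\sum\theta_\nu=0$. Given a cell, put $y_\nu=(a_\nu-\theta_\nu)/d$. Then $y_1+y_2+y_3=1$, and $\sigma$ is complex conjugation in these coordinates.

The real triangle $\triangle_a=\{y_\nu\ge0\}$ is embedded in $Z$. By the definition of a cell, it has a convex $\sigma$-invariant neighbourhood $U$ in which $D=\{y_1y_2y_3=0\}$. In particular, $U$ contains no triple point.

**Lemma 12.** *If $d$ is odd, then*
$$q^{-1}(U)\simeq\{w\in\mathbb C^3:\ w_1^2+w_2^2+w_3^2=1,\ (w_1^2,w_2^2,w_3^2)\in U\}, \tag{4.1}$$
*and $S_a=q^{-1}(\triangle_a)$ is a totally geodesic Lagrangian sphere. If $d$ is even, then $q^{-1}(\triangle_a)$ consists of two disjoint totally geodesic Lagrangian copies of $\mathbb{RP}^2$.*

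*Proof.* Nowhere vanishing functions have square roots on $U$. So over $U$, the covering is obtained by adjoining the square roots of
$$y_1y_3,\qquad y_2y_3,\qquad\prod_{\nu:\ a_\nu\text{ odd}}y_\nu .$$
If $d$ is odd, the last product has an odd number of factors. We then obtain all the $w_\nu=\sqrt{y_\nu}$, which proves (4.1). The preimage of $\triangle_a$ is the real unit sphere. The lifts of $\sigma$ differ by elements of $G$, so one of them restricts to $w\mapsto\bar w$, and it fixes this sphere.

If $d$ is even, the third root is redundant. Then $q^{-1}(U)$ consists of two copies of the quotient of (4.1) by $w\mapsto-w$, and the same argument applies to each copy. ∎

**Lemma 13.** *If $d$ is odd, some holomorphic $2$-form on $X$ has nonzero period on $S_a$.*

*Proof.* Let $A'_\nu$ be the set of elements of $A_\nu$ with the same parity as $a_\nu$. Its cardinality $t_\nu$ is divisible by $4$. Choosing integer representatives, put
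$$\Phi=\prod_\nu\prod_{b\in A'_\nu}\sin\frac{\pi(\theta_\nu-b)}N=\mathrm{const}\cdot\prod_\nu x_\nu^{-t_\nu/2}\prod_{b\in A'_\nu}(x_\nu-\zeta^b).$$
Modulo squares, $\Phi$ is the product of $v$ and of those $u_\nu$ for which $a_\nu$ is even. There are zero or two such indices, so $\sqrt\Phi$ is a rational function on $X$.

The form $\alpha=\Phi^{-1/2}d\theta_1\wedge d\theta_2$ is holomorphic on $X$:

- along the toric boundary, $d\theta_1\wedge d\theta_2$ has simple poles and $\Phi^{-1/2}$ vanishes;
- above $\tilde D\cup E$, the function $\Phi^{-1/2}$ has at most simple poles and $d\theta_1\wedge d\theta_2$ vanishes.

On $U$ we have $\Phi=y_1y_2y_3\Psi$, where $\Psi$ is nowhere zero and is real on $\triangle_a$. Hence $\alpha$ is a constant multiple of $\Psi^{-1/2}\,dw_1\wedge dw_2/w_3$. On $S_a$ this form is nowhere zero and has constant phase. ∎

### 4.2. Proof of Theorem A

The sets $B_\nu$ can be prescribed arbitrarily on any finite interval of integers. Indeed, we can add elements outside the interval to obtain the cardinalities of Definition 6, and then take $N$ large.

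Let $R\ge8$ be an integer and let $a=(0,0,1)$. We prescribe
$$a_\nu\in A_\nu,\qquad a_\nu+j\in B_\nu\quad\text{for }1\le|j|\le R .$$
We also prescribe that $(c,c,2-2c)$ be a cell, for some integer $c$ much larger than $R$. Let $X$ be the surface defined by such admissible data.

Statement 1 follows from Lemma 8 and Propositions 9 and 10.

By Lemma 12, the cell $a$ gives a sphere $S=S_a$, and the second cell gives an $\mathbb{RP}^2$. For the cell $a$ we may take $U=\{|y_\nu|<R\text{ for all }\nu\}$. In the coordinates $z=w/\sqrt R$, the open set (4.1) contains $Q_{1/R}$, and $S=S_{1/R}$. Lemma 4 gives
$$\mathrm{Area}(S)\le CR^{-1/2},$$
which is less than $\varepsilon$ for large $R$. This proves statement 2.

Statement 3 follows from Corollary 3, Corollary 5 and Lemma 13. ∎

## 5. Hypersurface singularities and $T$-singularities

Fix the data of Theorem C, and an integer $m\ge2$ divisible by $|\Lambda|$. Then $\Lambda$ is a subgroup of $G=(\mu_m)^{n+1}$. We replace the triangle of section 4 by a simplex, and square roots by $m$-th roots.

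### 5.1. A simplex in a ball quotient

Let $\mathbb B\subset\mathbb P^n$ be the ball of negative lines of the Hermitian form
$$h=-\sqrt2\,|\xi_0|^2+|\xi_1|^2+\dots+|\xi_n|^2 .$$
Let $\mathcal O$ be the ring of integers of $\mathbb Q(\sqrt2,i)$, and let $\Gamma$ be the principal congruence subgroup of level $N$ in $\mathrm U(h,\mathcal O)$. The Galois conjugate of $h$ under $\sqrt2\mapsto-\sqrt2$ is definite. So for large $N$, the quotient $M=\Gamma\backslash\mathbb B$ is a compact manifold. Complex conjugation $\sigma$ descends to $M$.

Choose a simplex $\triangle$ in the real points of $\mathbb B$, with rational vertices in the chart $\xi_0=1$. Let $y_0,\dots,y_n$ be its barycentric coordinates, extended as complex affine functions, so that $\sum y_i=1$. Then
$$H_i=\{y_i=0\}\cap\mathbb B=v_i^\perp\cap\mathbb B,$$
where $v_0,\dots,v_n\in\mathbb Z[\sqrt2]^{n+1}$ form a basis of $\mathbb C^{n+1}$. Let $D_i$ be the image of $H_i$ in $M$, and put $D=\sum D_i$. For divisors on $M$, write
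$$\langle A,B\rangle=A\cdot B\cdot K_M^{n-2}.$$

**Lemma 14.** *For $N$ large:*

1. *each $D_i$ is smooth, $D$ has simple normal crossings, and $\bigcap_iD_i=\emptyset$;*
2. *a convex $\sigma$-invariant neighbourhood $U$ of $\triangle$ embeds in $M$, and $D\cap U=\{y_0\cdots y_n=0\}$;*
3. *$K_M+D$ is nef, and $\langle\ ,\ \rangle$ is negative definite on the divisors supported on $D$.*

*These properties persist, for the preimages of the $D_i$, in every finite étale cover of $M$.*

*Proof.* We use the congruence argument of Millson [Mi]. Fix a large $R$, and suppose that $\gamma\in\Gamma$ and $\mathrm{dist}(\gamma H_i,H_j)\le R$. Then $h(\gamma v_i,v_j)$ is bounded in terms of $R$. Its Galois conjugate is bounded by the Cauchy–Schwarz inequality. It is also congruent to $h(v_i,v_j)$ modulo $N$. Since $\mathcal O$ is discrete in $\mathbb C^2$, for large $N$ we must have
$$h(\gamma v_i,v_j)=h(v_i,v_j). \tag{5.1}$$

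For $i=j$, this says that $\gamma v_i-v_i$ is isotropic. It is then zero, because the conjugate form is definite. Thus distinct translates of $H_i$ are at distance greater than $R$, and $D_i$ is a smooth compact divisor. Statement 2 follows, since the injectivity radius of $M$ tends to infinity with $N$.

Suppose that translates $\gamma_iH_i$, $i\in I$, have a common point. The vectors $\gamma_iv_i$ then lie in a positive definite hyperplane. By (5.1), they have the same Gram matrix as the $v_i$, $i\in I$. This matrix is indefinite if $I=\{0,\dots,n\}$. Otherwise it is positive definite, since the $v_i$ are independent and orthogonal to a vertex of $\triangle$. So $I$ is a proper subset and the $\gamma_iv_i$ are independent. This proves statement 1.

We check statement 3 in an arbitrary finite étale cover. A component $C$ of $D_i$ is a totally geodesic hypersurface, so
$$C|_C\equiv-\tfrac1{n+1}K_M|_C .$$
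Hence each $K_M+(n+1)D_i$ is nef, and so is their average $K_M+D$.

For $j\ne i$, the hypersurface $C\cap D_j$ has an embedded tube of radius $R/2$ in $C$. Its volume is therefore at most $\epsilon(R)\operatorname{vol}(C)$, where $\epsilon(R)\to0$ as $R\to\infty$. For large $R$ this gives $\langle C,D\rangle<0$ for every component $C$. Distinct components pair nonnegatively, so the matrix of $\langle\ ,\ \rangle$ is strictly diagonally dominant with negative diagonal. It is thus negative definite. ∎

We use the following result of Stover and Toledo [StT].

> *Let $M$ be a compact quotient of the ball of dimension $n\geq2$ by a torsion free congruence arithmetic lattice of simple type, and let $C\subset M$ be a smooth totally geodesic divisor. For every $m\ge2$, there is a finite étale cover of $M$ on which the pullback of $\mathcal O(C)$ has an $m$-th root.*

Apply this to each $D_i$, and replace $M$ by a common cover. Intersecting its group with the conjugate group, we may assume that $\sigma$ still acts on $M$.

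Take a base point inside $\triangle$. The $m$-th roots define a homomorphism $\rho:\pi_1(M\setminus D)\to G$, which sends every meridian of $D_i$ to the standard generator of the $i$-th factor. Since $\sigma$ reverses meridians, $\rho\cdot(\rho\circ\sigma_*)$ factors through $\pi_1(M)$, and it is $\sigma$-invariant. After passing to its kernel, we have $\rho\circ\sigma_*=\rho^{-1}$.

Let $q:\widehat X\to M$ be the branched $G$-cover defined by $\rho$. It is smooth and connected, and $\sigma$ lifts to it. Its canonical class
$$K_{\widehat X}=q^*\big(K_M+(1-\tfrac1m)D\big)=q^*\big(\tfrac1mK_M+(1-\tfrac1m)(K_M+D)\big)$$
is ample.

Since $\bigcap D_i=\emptyset$, an element of $G$ with a fixed point in $\widehat X$ has a coordinate equal to $1$. Hence $\Lambda$ acts freely. We set
$$X=\widehat X/\Lambda .$$
This is a projective manifold with ample canonical class, and $\omega_X$ pulls back to $\omega_{\widehat X}$.

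### 5.2. Symplectic embeddings

Let $V=\{z_0^m+\dots+z_n^m=1\}\subset\mathbb C^{n+1}$. As in Lemma 12, $q^{-1}(U)$ is $G$-equivariantly identified with
$$\{z\in V:\ (z_0^m,\dots,z_n^m)\in U\},$$
and some lift of $\sigma$ restricts to complex conjugation.

Put $\Sigma=q^{-1}(\triangle)$. It is the union of the $G$-translates of $\Sigma_+=V\cap\mathbb R_{\ge0}^{n+1}$, that is, Pham's skeleton [Ph]. For $m=2$ and $\Lambda$ trivial, it is a totally geodesic Lagrangian sphere.

**Lemma 15.** *There is a $G$-equivariant symplectic embedding of a neighbourhood of $\Sigma$ in $(V,\omega_0)$ into $(\widehat X,\omega_{\widehat X})$.*

*Proof.* Let $\Omega$ be the residue volume form of $V$. On $q^{-1}(U)$, the Einstein equation shows that $\psi_1=\log(\omega_{\widehat X}^n/|\Omega|^2)$ is a Kähler potential for $\omega_{\widehat X}$. A multiple $\psi_0$ of $|z|^2$ is a potential for $\omega_0$. Both are invariant under $G$ and $\sigma$.

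Apply Moser's argument to the Kähler forms with potentials $(1-s)\psi_0+s\psi_1$. The Moser vector field is a constant multiple of the gradient of $\psi_1-\psi_0$ for the metric at time $s$. It is therefore invariant under $G$ and $\sigma$. In particular it is tangent to the real locus and to each hypersurface $\{z_i=0\}$. So its flow preserves $\Sigma_+$, and hence $\Sigma$.

As $\Sigma$ is compact, the flow exists up to time $1$ on a neighbourhood of $\Sigma$. The time-one map is the required embedding. ∎

**Lemma 16.** *Let $W'\subset V$ be a compact $\Lambda$-invariant domain. Given a neighbourhood of $\Sigma$ in $(V,\omega_0)$, the domain $(W',c\,\omega_0)$ embeds in it symplectically and $\Lambda$-equivariantly for all small $c>0$.*

*Proof.* The orthogonal projection of $-z$ on $TV$ defines the flow
$$\dot z_i=-z_i+\lambda\,\bar z_i^{\,m-1},\qquad\lambda=\Big(\sum_j|z_j|^{2m-2}\Big)^{-1}.$$
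This is the downward gradient flow of $|z|^2/2$. It is equivariant, exists for all $t\ge0$, and pulls $\omega_0$ back to $e^{-2t}\omega_0$. For $y_i=z_i^m$ it reads
$$\dot y=m\,(p-y),\qquad p=\big(\lambda|z_i|^{2m-2}\big)_i\in\triangle .$$
Since $\triangle$ is convex, the distance from $y$ to $\triangle$ decays at least like $e^{-mt}$. So the flow carries $W'$ into any given neighbourhood of $\Sigma$. ∎

**Lemma 17.** *If $m>\deg f$, then $(W,\omega_0)$ embeds symplectically and $\Lambda$-equivariantly in $(V,\omega_0)$.*

*Proof.* Put $f_1=\sum z_i^m-1$ and $f_\tau=(1-\tau)f+\tau f_1$ for $\tau\in\mathbb C$. The projective hypersurface of degree $m$ defined by $f_\tau$ is smooth for $\tau=1$, hence for all $\tau$ outside a finite set. Choose a smooth path $\tau(s)$ from $0$ to $1$ which avoids this set and the origin for $s>0$. Transport points by
$$\dot z=-\dot\tau\,(f_1-f)\,\frac{\overline{\nabla f_\tau}}{|\nabla f_\tau|^2},\qquad\nabla f_\tau=\Big(\frac{\partial f_\tau}{\partial z_i}\Big)_i .$$
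This motion is $\Lambda$-equivariant and preserves the equation $f_\tau=0$. Its velocity is $\omega_0$-orthogonal to the hypersurfaces, so it preserves the restriction of $\omega_0$.

By compactness, the motion is defined on $W$ for $s\le s_0$, with $s_0>0$. For $s\ge s_0$ the velocity is bounded on $\{f_\tau=0\}$. Indeed, there $f_1-f=-f/\tau$ has degree at most $m-1$, while $|\nabla f_\tau|\ge c|z|^{m-1}$ for large $z$. So the motion continues up to $\tau=1$. ∎

Taking $m>\deg f$, composing the three embeddings and dividing by $\Lambda$, we obtain statement 1 of Theorem C.

### 5.3. Finiteness

We now prove statement 2, for any choice of $m$. We still write $q$ for the map $X\to M$, and let $\delta$ be its degree.

Let $X'$ be a projective manifold with a Kähler form $\omega'$, and let $\phi:(X',\omega')\to(X,\omega_X)$ be a symplectomorphism. It preserves the orientation and the first Chern class. In particular $K_{X'}$ is ample.

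By the Eells–Sampson theorem, $q\circ\phi$ is homotopic to a harmonic map $q':X'\to M$. As $\delta\neq0$, this map has real rank $2n\ge4$ somewhere. By Siu's theorem [Si], a harmonic map from a compact Kähler manifold to a compact ball quotient, of real rank at least $4$ somewhere, is holomorphic or antiholomorphic. The second case is excluded, because
$$q'^*K_M\cdot K_{X'}^{n-1}=q^*K_M\cdot K_X^{n-1}>0 .$$

Let $B$ be the direct image under $q'$ of the ramification divisor of $q'$. It is effective, and its class is determined topologically:
$$B\equiv q'_*(K_{X'}-q'^*K_M)\equiv q_*(K_X-q^*K_M)\equiv\delta\,(1-\tfrac1m)D .$$
Write $B-\delta(1-\frac1m)D=B_+-B_-$, where $B_\pm$ are effective without common component. Then $B_-$ is supported on $D$, and
$$\langle B_-,B_-\rangle=\langle B_-,B_+\rangle\ge0 .$$
Lemma 14 gives $B_-=0$. Then $B_+\equiv0$, so $B_+=0$. Thus $B$ is supported on $D$.

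Let $X'\to X''\to M$ be the Stein factorization of $q'$. By purity of the branch locus, the finite map $X''\to M$, of degree $\delta$, is étale over $M\setminus D$. The group $\pi_1(M\setminus D)$ is finitely generated, so there are finitely many possibilities for the normal variety $X''$. The manifold $X'$ is the canonical model of $X''$. This proves finiteness.

Finally, consider a smooth projective family over a disc having $X'$ as a fibre. The nearby fibres have ample canonical class. By Moser's theorem, their Kähler–Einstein forms are symplectomorphic to $\omega'$. By finiteness, uncountably many of them are isomorphic to one another. Lemma 2 then shows that all the fibres are isomorphic. Hence $X'$ is rigid, and by Corollary 3 it has no degeneration.

The last assertion of Theorem C is the case $m=2$, $\Lambda=1$. ∎

## 6. Applications

### 6.1. Symplectic mapping classes

*Proof of Corollary B.* Prescribe that, in the interval $[-3,3]$, the sets $A_1$ and $A_2$ consist of the even integers and $A_3$ of the odd integers. After a translation by $(c,c,-2c)$, with $c$ large and even, this is compatible with the choices of §4.2.

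The triples $(0,0,1)$, $(0,0,-1)$ and $(2,0,-1)$ are then cells with odd sum. Let $S_1,S_2,S_3$ be the corresponding spheres. The first two triangles meet only at $\theta=(0,0,0)$, and the last two only at $\theta=(1,0,-1)$. The first and the third are disjoint.

At a common vertex, the two triangles occupy opposite quadrants. So the two spheres meet transversally, like $\mathbb R^2$ and $i\mathbb R^2$, at the two points above the vertex. These points are exchanged by $g_{3,1}=g_{3,-1}$ in the first case, and by $g_{1,0}=g_{1,2}$ in the second. This element acts on each of the two spheres as a reflection. It reverses both orientations, so the two intersection points have the same sign. With suitable orientations,
$$(S_i\cdot S_j)=\begin{pmatrix}-2&2&0\\2&-2&2\\0&2&-2\end{pmatrix},$$
and this matrix is nondegenerate.

The Dehn twist along $S_i$ acts on homology by $x\mapsto x+(x\cdot S_i)S_i$. On the span of the $S_i$, these reflections give the geometric representation of the Coxeter group $(\mathbb Z/2\times\mathbb Z/2)*\mathbb Z/2$. This representation is faithful, and the group contains a non abelian free group. It has infinitely many roots, each represented by the image of some $S_i$ under a symplectomorphism.

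Since $X$ is rigid, every smooth projective family over a connected base containing $X$ is a fibre bundle with structure group $\mathrm{Aut}(X)$. This group is finite, because $K_X$ is ample. ∎

### 6.2. A rigid Calabi–Yau threefold

The question also has a negative answer in the Ricci-flat case. Both ingredients are known: the threefold is one of the fibre products studied by Schoen [Sc] and Schütt [Sch], and the sphere is a standard matching cycle, compare [SmT].

Let $S\to\mathbb P^1$ be the rational elliptic surface of the pencil
$$(x+y+z)(xy+yz+zx)=t\,xyz .$$
Its singular fibres are of types $I_6,I_3,I_2,I_1$, at $t=\infty,1,0,9$. Let $S'$ be its pullback by $t\mapsto1-t$.

The fibre product $S\times_{\mathbb P^1}S'$ has $36+6+6=48$ nodes, above $\infty,1,0$. Blowing up successively the components of these three fibres gives a projective small resolution $X$, which is a Calabi–Yau threefold [Sc]. Its Euler characteristic is $96$. The generic fibres of $S$ and $S'$ are not isogenous and have finite Mordell–Weil groups, so
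$$h^{1,1}(X)=3+(35+5+5)=48 .$$
Hence $h^{2,1}(X)=0$, that is $H^1(X,T_X)=0$.

**Proposition 18.** *The threefold $X$ has no degeneration, but it carries a Ricci-flat Kähler form, in a rational class, for which it contains a Lagrangian sphere.*

*Proof.* The first assertion is Corollary 3.

Choose rational Kähler forms $\omega_S$ and $\omega_{S'}$. The small resolution has a relatively ample divisor supported above $\{0,1,\infty\}$. So $X$ has a rational Kähler form equal to $\omega_S+\omega_{S'}$ outside any prescribed neighbourhood of these three fibres.

Let $\gamma$ be an embedded path from $9$ to $-8$ avoiding this neighbourhood. Let $T\subset S$ and $T'\subset S'$ be the Lefschetz thimbles over $\gamma$ issuing from the nodes above $9$ and $-8$ respectively. They are Lagrangian discs, so $T\times_\gamma T'$ is isotropic. In suitable coordinates $u,u'$ on the discs, it is $\{|u|^2+|u'|^2=1\}$. It is therefore a Lagrangian $3$-sphere in $X$.

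By the theorems of Yau and Moser, our Kähler form is symplectomorphic to the Ricci-flat form in its class. ∎
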